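\documentclass[10pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\dd}{\mathbf d}
\newcommand{\jD}{\langle D\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Soliton resolution without symmetry for the energy-critical inhomogeneous NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the focusing energy-critical equation $i\partial_tu+\Delta u+|x|^{-b}|u|^{4-2b}u=0$ on $\R^3$, for $b$ close to $2$ and all energies below $(1+\delta_0)^{1/(4-2b)}E(W)$, where $W$ is the ground state and $\delta_0>0$ is an absolute constant. Every forward-global solution in this range is bounded in $\dot H^1$ and converges to the sum of a free wave and at most one modulated ground state. No symmetry, spatial decay or a priori bound is assumed. We also classify finite-time blowup for data of comparable kinetic energy. The proof rests on a third-order monotonicity formula for a nonlinear regularization of the solution, and on a scale-invariant bound for the local mass which holds up to the blowup time.
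\end{abstract}

\section{Introduction}
The subject of this paper is the Cauchy problem
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|x|^{-b}|u|^\alpha u=0,\qquad u(0)=u_0\in\dot H^1(\R^3),
\end{equation}
where $0<b<2$ and $\alpha=4-2b$. The conserved energy
\[
E(u)=\int_{\R^3}\frac12|\nabla u|^2-\frac1{\alpha+2}|x|^{-b}|u|^{\alpha+2}\,dx
\]
is invariant under the scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$. The ground state and its orbit,
\[
W(x)=\Big(1+\frac{|x|^{2-b}}{3-b}\Big)^{-\frac1{2-b}},\qquad W_{[\theta,\lambda]}(x)=e^{i\theta}\lambda^{-1/2}W(x/\lambda),
\]
are stationary solutions, and $E(W)=\frac{\alpha}{2(\alpha+2)}\|\nabla W\|_{L^2}^2$. Up to the energy of $W$, the following is known.

\begin{theorem}[\cite{CHL,GM,Park,LYZ,CFM}]
Assume $\|\nabla u_0\|_{L^2}\le\|\nabla W\|_{L^2}$.\\
(a) If $0<b<\frac32$ and $E(u_0)<E(W)$, the solution scatters.\\
(b) If $0<b<\frac12$ or $b=1$, and $E(u_0)=E(W)$, the solution either scatters in both time directions or equals, up to symmetries, $W$ or a particular solution $W^-$ which converges to $W$.
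\end{theorem}

For (a) in the stated range see \cite[Theorem 1.1]{LYZ}. Part (b) is due to Liu, Yang and Zhang \cite{LYZ} and, for $b=1$, to Campos, Farah and Murphy \cite{CFM}. These papers also treat threshold data with $\|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}$ under a radial assumption. They follow the program of Kenig and Merle \cite{KM} and Duyckaerts and Merle \cite{DM} for $b=0$, whose nonradial three-dimensional case was treated recently in \cite{SZ,ChW}.

Above $E(W)$, the soliton resolution conjecture predicts that a global solution splits into radiation and finitely many decoupled solitons. For energy-critical waves this is known for bounded radial solutions \cite{DKM,JL}, and along a sequence of times without symmetry \cite{DJKM}. For Schr\"odinger equations, the published results we know of use integrability or a similar structure, such as self-duality \cite{KKO}. For pure powers, Tao \cite{Tao} and Liu and Soffer \cite{LS} separate the radiation from a localized part without identifying the latter. Duyckaerts, Kenig and Merle \cite{DKMp} extract compact profiles along a sequence of times. Nakanishi and Roy \cite{NR} describe radial solutions with energy slightly above $E(W)$ when $b=0$. The main obstacle is that the virial identity does not distinguish a soliton from a localized solution which keeps oscillating.

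We prove the conjecture for $b$ near $2$, without symmetry, in a range of energies which is exponentially large compared with $E(W)$. Let $T_+$ be the forward maximal time of existence (Proposition \ref{P:lwp}).

\begin{theorem}\label{T1}
There exist $\delta_0>0$ and $b_0<2$ with the following property. Let $b_0<b<2$, and let $u_0\in\dot H^1(\R^3)$ satisfy
\[
E(u_0)<(1+\delta_0)^{1/\alpha}E(W).
\]
If $T_+=\infty$, then $u$ is bounded in $\dot H^1$ on $[0,\infty)$, and for some $u_+\in\dot H^1$ one of the following holds as $t\to\infty$.\\
(a) $\|u(t)-e^{it\Delta}u_+\|_{\dot H^1}\to0$.\\
(b) There are $\theta(t)\in\R$ and $\lambda(t)>0$, with $\lambda(t)=o(\sqrt t)$, such that
\[
\big\|u(t)-W_{[\theta(t),\lambda(t)]}-e^{it\Delta}u_+\big\|_{\dot H^1}\to0 .
\]
\end{theorem}

Theorem \ref{T1} follows from the next result, which also covers finite-time blowup. Its hypothesis concerns the initial time only.

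\begin{theorem}\label{T2}
Let $b_0<b<2$ and $\|\nabla u_0\|_{L^2}^2\le(1+\delta_0)^{1/\alpha}\|\nabla W\|_{L^2}^2$. Then, with an absolute constant $C$,
\begin{equation}\label{morrey}
\sup_{0\le t<T_+}\ \sup_{R>0}\ \frac1{R^2}\int_{|x|\le R}|u(t,x)|^2dx\le C\big(\|\nabla u_0\|_{L^2}^2+\|\nabla W\|_{L^2}^2\big).
\end{equation}
If $T_+=\infty$, then (a) or (b) holds. If $T_+<\infty$, one of the following holds as $t\to T_+$.\\
(c) There are $u^*\in\dot H^1$, $\theta(t)$ and $\lambda(t)=o(\sqrt{T_+-t})$ such that $\|u(t)-W_{[\theta(t),\lambda(t)]}-u^*\|_{\dot H^1}\to0$.\\
(d) $\|\nabla u(t)\|_{L^2}\to\infty$.
\end{theorem}

\begin{remark}
The admissible energy would suffice for exponentially many copies of $W$, but at most one appears. Growth of the norm in infinite time is excluded as part of the conclusion. Finite-time blowup does occur, for instance for $u_0=2W$, which has negative energy (Lemma \ref{L:virial}). We do not know whether (c) occurs.
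\end{remark}

\begin{remark}
The exponential order of the energy bound is the right one for this statement. Minimizing the Hardy--Sobolev quotient over functions odd in $x_1$ gives a nonradial stationary solution. As $\alpha\to0$, its quotient is at most $\frac94+o(1)$, against $\frac14+o(1)$ for $W$. Its energy is therefore at most $(81+o(1))^{1/\alpha}E(W)$. For $b=0$, Chung and Han \cite{CH} have shown that sign-changing stationary states can even prevent resolution into fixed profiles.
\end{remark}

\begin{remark}
We do not compute $b_0$ or $\delta_0$, and our range of $b$ does not meet that of \cite{LYZ,CFM}. It also lies outside the range $b<\frac32$ of the local theory in \cite{AT,CCF}, so we include a proof of local well-posedness.
\end{remark}

The proof has three steps. We work in the Emden--Fowler variables $x=e^s\omega$, in which the stationary equation is autonomous (see \cite{CW}).

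The first step is a monotonicity formula. We use a functional $J$ of third order which, for radial functions and $\alpha=2$, is modelled on the third-order conserved quantity of the one-dimensional cubic NLS \cite{ZS}. Formally $\frac d{dt}J=2\|\partial_tu\|_{L^2}^2$ plus an error carrying a factor $\alpha$. The error is controlled as long as the scale-invariant local mass is not too large. However, $J$ is not defined on $\dot H^1$. We therefore split the solution as $\psi+z$, where $\psi$ is a nonlinear resolvent of Moreau--Yosida type which fixes the stationary solutions. We apply $J$ to $\psi$ and a bounded function of the dilation generator to $z$. The latter device is familiar from scattering theory (see \cite{LS}). No modulation parameter is ever differentiated.

The second step is the bound \eqref{morrey}. We combine the monotonicity formula with energy conservation on dyadic time intervals. The estimate closes because the potential $|x|^{-b}|u|^\alpha$ exceeds the critical Hardy potential only by a small amount.

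In the last step we show that $z$ scatters and that $\psi(t)$ is a Palais--Smale family. A weighted coercivity estimate leaves room for only one bubble.

Section \ref{s2} contains the Cauchy theory and the linear estimates, and Section \ref{s3} treats almost stationary functions. The three steps occupy Sections \ref{s4}, \ref{s5} and \ref{s6}. The Appendix proves the local results stated in Section \ref{s2}.

\section{Preliminaries}\label{s2}
From now on $\alpha\le\frac1{10}$, and $\alpha$ will be decreased finitely many times. We write $o_\alpha(1)$ for a quantity tending to $0$ with $\alpha$. Implicit constants are independent of $\alpha$, except in Subsection \ref{ss:cauchy}, in the Appendix, and in qualitative arguments.

\subsection{The equation on the cylinder}
Let $\C=\R\times\mathbb S^2$ and $\varphi(s,\omega)=e^{s/2}u(e^s\omega)$. Put
\[
L=-\partial_s^2-\Delta_\omega+\tfrac14,\qquad N(\varphi)=|\varphi|^\alpha\varphi,\qquad G(\varphi)=L\varphi-N(\varphi).
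\]
Then \eqref{nls} becomes
\begin{equation}\label{cyl}
ie^{2s}\partial_t\varphi=G(\varphi),
\end{equation}
and scaling becomes translation in $s$. On $\C$ we write $\|\cdot\|$ for the $L^2$ norm, $(v,w)=\Re\int v\bar w$ and $\|v\|_{H^r}=\|L^{r/2}v\|$. Thus $\|\varphi\|_{H^1}=\|\nabla u\|_{L^2}$ and $\|\varphi\|=\|u/|x|\|_{L^2}$. The symbol $\nabla$ on $\C$ stands for $\partial_s$ and the three rotation fields, and
\[
D=-i\partial_s,\qquad v^\flat=e^{-s}v,\qquad L_\pm=e^{\mp s}Le^{\pm s}=L\mp2\partial_s-1 .
\]
We identify operators with their symbols, so that $D=\xi$ and $L=\xi^2+\ell(\ell+1)+\frac14$ on spherical harmonics of degree $\ell$. From $|L_+|^2=(L-1)^2+4\xi^2$ we get
\begin{equation}\label{Lplus}
|L_+|\ge\tfrac34,\qquad|L_+|\approx L .
\end{equation}

Up to a translation, $W$ corresponds to
\[
\mathcal W(s)=\Big(\frac{\alpha+2}8\Big)^{1/\alpha}\operatorname{sech}^{2/\alpha}\frac{\alpha s}4 .
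\]
Let $\mathcal M=\{0\}\cup\{e^{i\theta}\mathcal W(\cdot-s_0):\theta,s_0\in\R\}$. The formula for $\mathcal W$ gives
\begin{equation}\label{Wfacts}
|\mathcal W'|\le\tfrac12\mathcal W,\qquad\mathcal W^\alpha\le\tfrac12,\qquad\|\mathcal W\|_{H^2}\lesssim\|\mathcal W\|_{H^1},\qquad\|\mathcal W\|_{H^1}^\alpha=\tfrac14+o_\alpha(1).
\end{equation}
The quantity
\[
\mu(\varphi)=\sup_{j\in\mathbb Z}\|\varphi\|_{L^2([j,j+1]\times\mathbb S^2)}
\]
is comparable to $\sup_RR^{-1}\|u\|_{L^2(|x|\le R)}$.

\begin{lemma}\label{L:mult}
Let $\mu(\varphi)\le3^{-1/\alpha}$ and $V_\varphi=(|\varphi|^\alpha-\frac12)_+$. Then $\|V_\varphi w\|\le o_\alpha(1)\|w\|_{H^{1/4}}$. Consequently, if $|h|\lesssim(1+|\varphi|^\alpha)|w|$, then
\[
\|h\|\lesssim\|w\|_{H^{1/4}},\qquad\|h\|_{H^{-1/4}}\lesssim\|w\| .
\]
\end{lemma}
\begin{proof}
Where $V_\varphi\ne0$ we have $V_\varphi^{12}\le(2|\varphi|^\alpha)^{2/\alpha}=4^{1/\alpha}|\varphi|^2$. So the integral of $V_\varphi^{12}$ over each shell $[j,j+1]\times\mathbb S^2$ is at most $(4/9)^{1/\alpha}$. Apply H\"older's inequality and $H^{1/4}\subset L^{12/5}$ on each shell, and sum. The last estimate follows by duality.
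\end{proof}

\subsection{The Cauchy problem}\label{ss:cauchy}
A solution on an interval $I$ is a function $u\in C(I;\dot H^1)\cap C^1(I;\dot H^{-1})$ satisfying \eqref{nls}. The next two statements are proved in the Appendix.

\begin{proposition}\label{P:lwp}
Every $u_0\in\dot H^1$ generates a unique maximal solution, and its energy is conserved. For real radial $a\in C_c^\infty(\R^3)$, the function $\mathcal V(t)=\int a|u|^2$ satisfies $\mathcal V'=2\Im\int\bar u\,\nabla a\cdot\nabla u$ and
\[
\mathcal V''=\int4\,\partial_{jk}a\,\Re(\partial_ju\,\partial_k\bar u)-\Delta^2a\,|u|^2-\frac{2\alpha\Delta a+4b\,|x|^{-2}x\cdot\nabla a}{\alpha+2}\,|x|^{-b}|u|^{\alpha+2}\,dx .
\]
\end{proposition}

\begin{lemma}\label{L:time}
On every compact subinterval $I$ of the lifespan,
\[
\int_I\|\varphi(t+h)-\varphi(t)\|^2dt=o(h)\quad\text{as }h\to0,\qquad\int_I\|G(\varphi(t))^\flat\|_{H^{-1}}^2dt<\infty .
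\]
\end{lemma}

The following lemma uses the localized virial argument of Ogawa and Tsutsumi \cite{OT} at all large scales at once, in the spirit of Merle and Rapha\"el \cite{MR}.

\begin{lemma}\label{L:virial}
If $T_+=\infty$, then $\liminf_{t\to\infty}\|\nabla u(t)\|_{L^2}^2\le\frac{2(\alpha+2)}\alpha E(u_0)$.
\end{lemma}
\begin{proof}
Choose a radial $a\in C_c^\infty$ with $a\ge0$, $a=|x|^2$ for $|x|\le1$, and Hessian at most $2I$. Let $\mathcal V_R$ correspond to $R^2a(x/R)$, and let $h_R(t)=\int_{|x|>R}|x|^{-2}|u|^2$. By the H\"older and Sobolev inequalities,
\[
\int_{|x|>R}|x|^{-b}|u|^{\alpha+2}\lesssim h_R^{b/2}\|\nabla u\|_{L^2}^{3\alpha/2}.
\]
Fix $0<\epsilon<\alpha$. By Proposition \ref{P:lwp} there is $h_0>0$ such that, whenever $h_R(t)\le h_0$,
\begin{equation}\label{vir}
\mathcal V_{R'}''(t)\le8(\alpha+2)E(u_0)+\epsilon-(4\alpha-\epsilon)\|\nabla u(t)\|_{L^2}^2\qquad\text{for all }R'\ge R .
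\end{equation}
As $R\to\infty$, dominated convergence gives $\sum_{j\ge0}(2^jR)^{-4}\mathcal V_{2^jR}(0)\to0$. Also $|\mathcal V_R'(0)|\lesssim\mathcal V_R(0)^{1/2}\|\nabla u_0\|_{L^2}=o(R^2)$. If $t\le cR^2$ and $h_R\le h_0$ on $[0,t]$, then integrating \eqref{vir} twice gives
\[
h_R(t)\lesssim\sum_{j\ge0}(2^jR)^{-4}\mathcal V_{2^jR}(t)\lesssim o(1)+c^2 .
\]
For small $c$ and large $R$, continuity shows that \eqref{vir} holds on all of $[0,cR^2]$. Integrate it twice with $R'=R$, use $\mathcal V_R(cR^2)\ge0$, and let $R\to\infty$ and then $\epsilon\to0$.
\end{proof}

\subsection{Linear estimates}
Let $M$ be large and $m=M^2$. For $\frac12<\gamma<1$ define
\[
F(\xi)=\int_0^\xi(1+\zeta^2/m)^{-\gamma}d\zeta,\qquad F_1(\xi)=F(\xi-i),\qquad\Phi=-\Im F_1,\qquad q(z)=(Lz,F(D)z).
\]
The function $F$ is odd, and it is analytic and $O_\gamma(M)$ in $|\Im\xi|\le2$. For real $\xi$,
\begin{equation}\label{Fsym}
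F_1=F+O(1),\qquad\Phi(\xi)=\int_0^1\Re F'(\xi-i\tau)\,d\tau\approx(1+\xi^2/m)^{-\gamma}.
\end{equation}
Consider the equation
\begin{equation}\label{lin}
ie^{2s}\partial_tz=Lz-\sigma,\qquad\text{and put}\quad g=(Lz)^\flat .
\end{equation}
On $\R^3$ this is the free Schr\"odinger equation with a source. Part (a) below contains a smoothing estimate of Kato--Yajima type \cite{KY}.

\begin{lemma}\label{L:lin}
Let $z\in C([t_1,t_2];H^1)$ solve \eqref{lin}, with $\jD^\gamma\sigma^\flat\in L^2_tL^2$.\\
(a) With a constant depending only on $\gamma$,
\begin{equation}\label{kato}
\|z\|_{L^\infty_tH^1}+\|\jD^{-\gamma}g\|_{L_t^2L^2}\lesssim\|z(t_1)\|_{H^1}+\|\jD^\gamma\sigma^\flat\|_{L_t^2L^2}.
\end{equation}
Moreover, in integrated form,
\begin{equation}\label{linid}
\frac d{dt}\|z\|_{H^1}^2=2(g,i\sigma^\flat),\qquad\frac d{dt}q(z)=2(\Phi g,g)+2(F_1g,i\sigma^\flat).
\end{equation}
(b) Suppose that $z(t_1)=0$, that $\sigma$ is supported in a time interval $I'$, and that $I$ is a later interval at distance $d>0$ from $I'$. Then
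\[
\|\jD^{-3/4}g\|_{L^2(I\times\C)}\lesssim\big(|I||I'|d^{-2}\big)^{1/6}\|\jD^{3/4}\sigma^\flat\|_{L^2(I'\times\C)}.
\]
\end{lemma}
\begin{proof}
(a) First let the datum and the source be smooth and compactly supported in $\C$. The corresponding function on $\R^3$ is then Schwartz, so $Lz\in L^2\cap e^sL^2$ and $(F(D)Lz)^\flat=F_1g$. Since $e^s\partial_tz=-ig+i\sigma^\flat$, we obtain \eqref{linid}. Using \eqref{Fsym} with one fixed $M$, the bound $|q(z)|\lesssim M\|z\|_{H^1}^2$ and Cauchy--Schwarz, we deduce \eqref{kato}. The general case follows by density and uniqueness for the free equation. Uniqueness applies because $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^1(\R^3)$.

(b) The unitary map $h\mapsto e^{3s/2}h(e^s\omega)$ from $L^2(\R^3)$ to $L^2(\C)$ sends $x\cdot\nabla+\frac32$ to $\partial_s$. Up to signs, it sends the Laplacian of the solution to $g$ and the source to $\sigma^\flat$. Since $[e^{it\Delta},x\cdot\nabla+\frac32]=2it\Delta e^{it\Delta}$, we have $\|\jD^{-1}\Delta e^{it\Delta}\jD^{-1}\|\le|t|^{-1}$. So the map $\jD^\gamma\sigma^\flat\mapsto1_I\jD^{-\gamma}g$ has norm at most $(|I||I'|)^{1/2}/d$ for $\gamma=1$. It is bounded for $\gamma=\frac58$ by (a). Complex interpolation gives the claim.
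\end{proof}

From now on $\gamma=\frac34$.

\section{Almost stationary functions}\label{s3}
The weight $e^{-s}$ lies strictly between the first two indicial weights $e^{-s/2}$ and $e^{-3s/2}$ of $L$. This gives a global coercivity estimate modulo a single element of $\mathcal M$. Define
\[
Y(\psi)=\alpha|\psi|^{\alpha-2}\Im(\bar\psi\,\partial_s\psi)\,\psi,
\]
with the value $0$ where $\psi=0$.

\begin{lemma}\label{L:coer}
Let $\psi\in H^2$ satisfy $|\psi|^\alpha\le\frac12$ and $G(\psi)^\flat\in L^2$. There is $U\in\mathcal M$ such that
\[
\|(\psi-U)^\flat\|_{H^2}\lesssim\|G(\psi)^\flat\|,\qquad\|Y(\psi)^\flat\|\lesssim\alpha\|G(\psi)^\flat\| .
\]
In particular, if $G(\psi)=0$ then $\psi\in\mathcal M$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} We find $U\in\mathcal M$ with $\varepsilon:=\psi-U\in e^sH^2$. Let $\chi_-$ be a smooth cutoff to $s<0$. Expansion in spherical harmonics and variation of constants give the following standard fact. If $v\in H^2$ and $Lv\in e^{\rho s}L^2$ with $\frac12<\rho\le1$, then $v-c\chi_-e^{s/2}\in e^{\rho s}H^2$ for some $c\in\mathbb C$.

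Let $0<\rho<\frac12$ and $w=e^{-\rho s}/(1+\epsilon e^{-\rho s})$. Then $(L\psi,w^2\psi)\ge(\frac14-\rho^2)\|w\psi\|^2$, and $\psi\to0$ uniformly as $s\to-\infty$. Pairing $L\psi=G(\psi)+N(\psi)$ with $w^2\psi$ and letting $\epsilon\to0$ gives $\psi\in e^{\rho s}L^2$. By the equation, $\psi\in e^{\rho s}H^2$, so $|\psi|\lesssim e^{\rho s}$.

Hence $L\psi\in e^{\rho_1s}L^2$ for $\frac12<\rho_1<\frac{1+\alpha}2$, and $\psi-c\chi_-e^{s/2}\in e^{\rho_1s}H^2$ for some $c$. There is exactly one $U\in\mathcal M$ with $U=ce^{s/2}+O(e^{(1+\alpha)s/2})$ as $s\to-\infty$. For this $U$ we have $\varepsilon\in e^{\rho_1s}H^2$ and
\[
L\varepsilon=G(\psi)+N(\psi)-N(U),\qquad|N(\psi)-N(U)|\lesssim e^{\alpha s/3}|\varepsilon| .
\]
Each further use of the standard fact raises the exponent by $\alpha/3$, up to $1$. The new constant $c$ vanishes because $\rho_1>\frac12$. After finitely many steps, $\varepsilon\in e^sH^2$.

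\textbf{Step 2.} We have $|N(\psi)-N(U)|\le\frac{1+\alpha}2|\varepsilon|\le0.55|\varepsilon|$, so $\|L_+\varepsilon^\flat\|\le\|G(\psi)^\flat\|+0.55\|\varepsilon^\flat\|$. The first estimate follows from \eqref{Lplus}. If $U\neq0$, then $\partial_sU/U$ is real and bounded by $\frac12$, so
\[
\Im(\bar\psi\,\partial_s\psi)=\Im\Big(\bar\psi\Big(\partial_s\varepsilon-\frac{\partial_sU}U\varepsilon\Big)\Big).
\]
Thus $|Y(\psi)|\le\alpha(|\partial_s\varepsilon|+|\varepsilon|)$, which is also clear if $U=0$. The second estimate follows.
\end{proof}

We also need the decomposition of Palais--Smale sequences, which goes back to Struwe \cite{St} and Lions \cite{Li}. The power $\alpha+2$ is subcritical on $\C$, and the Brezis--Lieb argument \cite{BL} gives
\begin{equation}\label{BL}
v_n\rightharpoonup v\ \text{ in }H^1\quad\Longrightarrow\quad G(v_n)-G(v_n-v)\to G(v)\ \text{ in }H^{-1}.
\end{equation}

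\begin{lemma}\label{L:PS}
Let $r_n$ be bounded in $H^1$, with $G(r_n)\to0$ in $H^{-1}$. Along a subsequence,
\[
r_n=\sum_{j=1}^\kappa U^j(\cdot-s_n^j)+o(1)\quad\text{in }H^1,
\]
where $0\le\kappa<\infty$, $U^j\ne0$, $G(U^j)=0$ and $s_n^{j+1}-s_n^j\to\infty$.
\end{lemma}
\begin{proof}
We have $\|r_n\|_{H^1}^2=\int|r_n|^{\alpha+2}+o(1)$. If $r_n\not\to0$, then $\mu(r_n)\not\to0$ by the Sobolev inequality on shells. So some translates of $r_n$ have a nonzero weak limit, which is stationary. By \eqref{BL} we may subtract it and repeat. Each step lowers the limit of $\|r_n\|^2_{H^1}$ by at least a fixed amount.
\end{proof}

\section{The monotonicity formula}\label{s4}
\subsection{Splitting of the solution}
Let $\Lambda=(L+m)^{1/2}$, so that $\Lambda\ge M$. By a weight we mean a smooth function $w(s)>0$ with $|w'|\le w$ and $|w''|\lesssim w$. Until $M$ is fixed, any dependence of constants on $M$ is indicated.

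\begin{lemma}\label{L:split}
Let $M$ be large, let $\alpha$ be small depending on $M$, and let $\varphi\in H^1$ satisfy $\mu(\varphi)\le3^{-1/\alpha}$. Let $w$ be a weight.\\
(a) If $v\in H^1$ and $(L+m)v-h=O\big((1+|\varphi|^\alpha)|v|\big)$, then $\|\Lambda(wv)\|\lesssim\|\Lambda^{-1}(wh)\|$.\\
(b) There is a unique $\psi\in H^2$ with $|\psi|^\alpha\le\frac12$ and
\begin{equation}\label{yosida}
G(\psi)=m(\varphi-\psi).
\end{equation}
It satisfies $\|\psi\|_{L^\infty}\lesssim_M\mu(\varphi)$ and $\|w\psi\|_{H^2}\lesssim_M\|w\varphi\|$. The map $\varphi\mapsto\psi$ is Lipschitz from $L^2$ to $H^2$.
\end{lemma}
\begin{proof}
(a) For bounded $w$, pair with $w^2v$ and use $((L+m)v,w^2v)=\|\Lambda(wv)\|^2-\|w'v\|^2$. By Lemma \ref{L:mult}, the other terms are $O(M^{-7/4})\|\Lambda(wv)\|^2$. In general, apply this to $w/(1+\epsilon w)$ and let $\epsilon\to0$.

(b) The equation reads $\psi=(L+m)^{-1}(m\varphi+N(\psi))$. Part (a) with $w=\operatorname{sech}(s-s_0)$, elliptic regularity and $H^2\subset L^\infty$ give $\|m(L+m)^{-1}\varphi\|_{L^\infty}\lesssim_M\mu(\varphi)$. The operator $(L+m)^{-1}$ has norm at most $1/m$ on $L^2$ and on $L^\infty$, and $N$ is $1$-Lipschitz on $\{|\psi|^\alpha\le\frac12\}$. So for small $\alpha$ we have a contraction on $\{\psi\in L^2:|\psi|^\alpha\le\frac12\}$, and its fixed point obeys the $L^\infty$ bound. The remaining bounds follow from (a) and the equation.
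\end{proof}

Given $\varphi$, we always denote by $\psi$ the solution of \eqref{yosida}, and we put
\[
z=\varphi-\psi,\qquad y=z^\flat,\qquad f=N(\varphi)-N(\psi).
\]
Then $|f|\lesssim(1+|\varphi|^\alpha)|z|$, and
\begin{equation}\label{GG}
G(\psi)=mz,\qquad G(\varphi)=(L+m)z-f .
\end{equation}

\subsection{The third-order functional}
Define
\[
J(\psi)=\Big(G(\psi)-\frac\alpha{\alpha+2}N(\psi),\,D\psi\Big).
\]
An integration by parts shows that the gradient of $(N(\psi),D\psi)$ is $(\alpha+2)|\psi|^\alpha D\psi$. Also $DN(\psi)-(1+\alpha)|\psi|^\alpha D\psi=-Y(\psi)$. Therefore
\begin{equation}\label{Jprime}
J'(\psi)=2DG(\psi)-2Y(\psi).
\end{equation}
Note that $|J(\psi)|+|q(z)|\lesssim_M\|\varphi\|_{H^1}^2$.

\begin{proposition}\label{P:mono}
There are absolute constants $A$ and $M$ such that the following holds for small $\alpha$. Let $u$ be a solution with $\mu(\varphi(t))\le3^{-1/\alpha}$ on $[t_1,t_2]$, and put $\dd(t)=\|\jD^{-3/4}(Lz(t))^\flat\|^2$. Then
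\begin{equation}\label{mono}
\int_{t_1}^{t_2}\dd(t)\,dt\lesssim\Big[J(\psi)+Aq(z)\Big]_{t_1}^{t_2}.
\end{equation}
The function $z$ solves \eqref{lin}. For almost every $t$ there is $U(t)\in\mathcal M$ such that
\begin{equation}\label{control}
\|z^\flat\|_{H^{5/4}}+\|(\psi-U)^\flat\|_{H^2}+\|\sigma^\flat\|_{H^{3/4}}+\|e^s\partial_t\varphi\|_{H^{-3/4}}+\|e^s\partial_t\psi\|_{H^1}\lesssim\dd^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. The equations.} By Lemma \ref{L:time}, \eqref{GG} and Lemma \ref{L:split}(a), we have $y\in L^2_tH^1$ and $e^s\partial_t\varphi\in L^2_tH^{-1}$. Apply Lemma \ref{L:split}(a) with $w=e^s$ to time differences of \eqref{yosida}. This gives $e^s\partial_t\psi\in L_t^2H^1$ and
\[
(L+m-N'(\psi))\partial_t\psi=m\,\partial_t\varphi .
\]
Define $p\in L^2_tH^1$ by
\begin{equation}\label{pdef}
ie^s\partial_t\psi=m(y+p).
\end{equation}
Inserting \eqref{cyl} and \eqref{GG}, we find
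\[
(L_-+m)(y+p)-\mathcal B(y+p)=(L_++m)y-f^\flat,
\]
where $\mathcal Bv=iN'(\psi)(-iv)$ satisfies $|\mathcal Bv|\le|v|$. Since $L_+-L_-=-4\partial_s$,
\[
p=-4\Lambda^{-2}\partial_sy+p_1,\qquad p_1=\Lambda^{-2}\big(-2\partial_sp+p+\mathcal B(y+p)-f^\flat\big).
\]
Lemma \ref{L:mult} gives $\|\Lambda p_1\|\lesssim\|p\|+M^{-3/4}\|y\|$. Also $\|p\|\le M^{-1}\|\Lambda p\|$. Hence, for large $M$,
\begin{equation}\label{pest}
\|\Lambda p\|\lesssim\|y\|,\qquad\|\Lambda p_1\|\lesssim M^{-3/4}\|y\| .
\end{equation}
Subtracting \eqref{pdef} from \eqref{cyl} shows that $z$ solves \eqref{lin} with
\begin{equation}\label{sigma}
\sigma^\flat=f^\flat+mp=-4m\Lambda^{-2}\partial_sy+\sigma_1,\qquad\sigma_1=f^\flat+mp_1 .
\end{equation}

\textbf{Step 2. The source.} For almost every $t$, Lemma \ref{L:coer} provides $U(t)\in\mathcal M$ such that $\varepsilon=\psi-U$ satisfies
\begin{equation}\label{epsest}
\|\varepsilon^\flat\|_{H^2}\lesssim m\|y\|,\qquad\|Y(\psi)^\flat\|\lesssim\alpha m\|y\| .
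\end{equation}
By \eqref{Wfacts}, $|\nabla\psi|\lesssim|\psi|+|\varepsilon|+|\nabla\varepsilon|$. Treating the cases $|z|\le\frac12|\psi|$ and $|z|>\frac12|\psi|$ separately, we see that $|N'(\varphi)-N'(\psi)||\psi|\lesssim(1+|\varphi|^\alpha)|z|$. Since $\nabla f=N'(\varphi)\nabla z+(N'(\varphi)-N'(\psi))\nabla\psi$, it follows that
\[
|f^\flat|+|\nabla f^\flat|\lesssim(1+|\varphi|^\alpha)\big(|y|+|\nabla y|+|\varepsilon^\flat|+|\nabla\varepsilon^\flat|\big).
\]
The $H^{-1/4}$ estimate of Lemma \ref{L:mult} now gives $\|\sigma^\flat\|_{H^{3/4}}\lesssim_M\|y\|_{H^1}$. So Lemma \ref{L:lin} applies, with $g=L_+y$. In particular $\dd$ is integrable and, by \eqref{Lplus}, $y\in L_t^2H^{5/4}$. All the bounds in \eqref{control} follow, with constants depending on $M$.

Put $\mathcal N=\|\Lambda^{5/4}y\|$. The $L^2$ estimate of Lemma \ref{L:mult} gives
\[
\|f^\flat\|\lesssim M^{-1}\mathcal N,\qquad\|\Lambda f^\flat\|\lesssim\mathcal N+m\|y\|\lesssim M^{3/4}\mathcal N .
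\]
Interpolating, and using \eqref{pest} for $p_1$, we obtain
\begin{equation}\label{sig1}
\|\Lambda^{3/4}\sigma_1\|\lesssim M^{5/16}\mathcal N .
\end{equation}

\textbf{Step 3. The derivative of $J$.} We first justify the chain rule. Let $v=\psi(t+h)-\psi(t)$. For $0\le\tau\le1$, the difference $\big||\psi+\tau v|^\alpha-|\psi|^\alpha\big|$ is at most $|v|^\alpha$, and its product with $|\psi|$ is $O(|v|)$. Using again $|\partial_s\psi|\lesssim|\psi|+|\varepsilon|+|\partial_s\varepsilon|$, we get
\[
|J(\psi+v)-J(\psi)-(J'(\psi),v)|\lesssim\|v\|_{H^2}^2+\|v\|_{L^\infty}^\alpha\|\varepsilon^\flat\|_{H^1}\|e^sv\| .
\]
The time integral of the right side is $o(h)$, by Lemmas \ref{L:time} and \ref{L:split}(b), \eqref{epsest} and Step 1. Moreover $J'(\psi)^\flat\in L^2_tL^2$, and $e^sv/h\to e^s\partial_t\psi$ in $L_t^2L^2$. Dividing by $h$ and integrating shows that $J(\psi)$ is absolutely continuous, with derivative $(J'(\psi)^\flat,e^s\partial_t\psi)$.

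By \eqref{Jprime}, \eqref{GG} and \eqref{pdef},
\[
\frac d{dt}J(\psi)=2m^2(\partial_sy+y,\,y+p)+2m\big(Y(\psi)^\flat,\,i(y+p)\big).
\]
Here $(\partial_sy,y)=0$ and $(\partial_sy,p)=-4\|\Lambda^{-1}\partial_sy\|^2-(y,\partial_sp_1)$. By \eqref{pest} and \eqref{epsest},
\[
\frac d{dt}J(\psi)\ge\big(2-C\alpha-CM^{-3/4}\big)m^2\|y\|^2-8m^2\|\Lambda^{-1}\partial_sy\|^2 .
\]
By \eqref{Lplus} and \eqref{Fsym}, $\Phi|L_+|^2\gtrsim M^{3/2}L^2\Lambda^{-3/2}$. Since $\Lambda\ge M$, this yields the symbol bounds
\begin{equation}\label{symb}
\frac{m^2\xi^2}{\Lambda^2}\le\frac{m^2}{16}+\frac{4m^2L^2}{\Lambda^4}\le\frac{m^2}{16}+C\Phi|L_+|^2,\qquad M^{3/2}\Lambda^{5/2}\lesssim m^2+\Phi|L_+|^2 .
\end{equation}
Thus, for large $M$ and small $\alpha$, and with an absolute constant $C_0$,
\begin{equation}\label{dJ}
\frac d{dt}J(\psi)\ge m^2\|y\|^2-C_0(\Phi g,g).
\end{equation}

\textbf{Step 4. The derivative of $q$.} By \eqref{linid} and \eqref{sigma},
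\[
\frac d{dt}q(z)=2(\Phi g,g)+8m\big(F_1L_+y,\,D\Lambda^{-2}y\big)+2(F_1L_+y,\,i\sigma_1).
\]
We have $F_1L_+=FL+O(\Lambda^2)$ and $\xi F(\xi)\ge0$. So the second term is at least $-Cm\|\Lambda^{1/2}y\|^2\ge-CM^{1/2}\mathcal N^2$. By \eqref{sig1}, the third term is $O(M^{21/16}\mathcal N^2)$. The second bound in \eqref{symb} then gives
\[
\frac d{dt}q(z)\ge2(\Phi g,g)-CM^{-3/16}\big(m^2\|y\|^2+(\Phi g,g)\big).
\]
Take $A=C_0+1$, and then $M$ large. Adding \eqref{dJ}, we get $\frac d{dt}(J+Aq)\ge(\Phi g,g)\gtrsim\dd$.
\end{proof}

The constants $A$ and $M$ are now fixed, and implicit constants may depend on them.

\section{A priori bound for the local mass}\label{s5}
Let $K^2=\|\nabla u_0\|_{L^2}^2+\|\nabla W\|_{L^2}^2$.

\begin{proposition}\label{P:apriori}
There is an absolute constant $\delta\in(0,\frac1{12})$ such that the following holds for small $\alpha$. If $\mu(\varphi(t))\le(\frac14+\frac\delta2)^{1/\alpha}$ on $[0,t^*]\subset[0,T_+)$, then $\mu(\varphi(t^*))\lesssim K$.
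\end{proposition}

By scaling we take $t^*=1$. Proposition \ref{P:mono} applies on $[0,1]$. For $\alpha$ small depending on $\delta$, Lemma \ref{L:split}(b) gives
\begin{equation}\label{nearHardy}
|\psi|^\alpha\le\tfrac14+\delta .
\end{equation}
For $k\ge0$ let $I_k=[1-e^{-2k},1-e^{-2k-2}]$, and put
\[
X_k=\int_{I_k}\dd\,dt,\qquad X_*=\sup_kX_k<\infty,\qquad P_k=\sum_{j\le k}e^{-(k-j)/3}X_j ,
\]
with $X_k=0$ for $k<0$. Set $t_{-1}=0$. For $k\ge0$ choose $t_k\in I_k$ at which \eqref{control} holds and $\dd(t_k)\lesssim e^{2k}X_k$. Our aim is to prove $X_*\lesssim K^2$.

\subsection{The mass of a shell}
Let $a_j(t)$ be the $L^2$ norm of $\varphi(t)$ on $\{|s+j|\le1\}$.

\begin{lemma}\label{L:shell}
We have $\sup_{[0,1]}\mu(\varphi)\lesssim K+X_*^{1/2}$. Moreover, for $l\ge0$ and $j\le l$,
\[
a_j(t_l)\lesssim K+\sum_{j-1\le i\le l}e^{j-i}X_i^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\chi(s)$ be a bump function equal to $1$ on the shell. Write $\varphi=U+(\psi-U)+z$. By \eqref{control}, the $H^1$ norm of $\varphi$ on the support of $\chi$ is $O(K+e^{-j}\dd^{1/2})$. By \eqref{cyl},
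\[
\frac d{dt}\|\chi\varphi\|^2=2\int\partial_s(\chi^2e^{-2s})\Im(\bar\varphi\,\partial_s\varphi)=O\big(e^{2j}\|\chi\varphi\|(K+e^{-j}\dd^{1/2})\big).
\]
Let $I=[t-e^{-2j},t]\cap[0,1]$. If $0\in I$, integrate from $0$ to $t$. Otherwise integrate from $t'$ to $t$ and average over $t'\in I$. In both cases
\[
a_j(t)\lesssim K+e^j\int_I\dd^{1/2}\le K+e^j\sum_i|I\cap I_i|^{1/2}X_i^{1/2}.
\]
The lengths $|I_i|$ are geometric, so $\sum_i|I\cap I_i|^{1/2}\lesssim|I|^{1/2}\le e^{-j}$. This gives the first claim. For $t=t_l$ and $j\le l$, only the indices $j-1\le i\le l$ occur, which gives the second.
\end{proof}

\subsection{Localization in time}
\begin{lemma}\label{L:local}
There are absolute constants $\delta$ and $C_*$ such that, for every $n\ge2$, all $\alpha$ small depending on $n$, and $-1\le k<l\le k+n$,
\begin{equation}\label{star}
\sum_{k<j<l}X_j\le C_*(nK^2+P_k)+\tfrac14X_* .
\end{equation}
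\end{lemma}
\begin{proof}
Let $X=\int_{t_k}^{t_l}\dd\,dt$, which bounds the left side. Write $[\,\cdot\,]$ for the increment from $t_k$ to $t_l$.

\textbf{Step 1. The incoming wave.} Let $z_0$ solve \eqref{lin} with zero source and $z_0(t_k)=z(t_k)$. Put $g_0=(Lz_0)^\flat$ and $X^0=\int_{t_k}^1\|\jD^{-3/4}g_0\|^2dt$. By Duhamel's formula, $z_0$ is the sum of the free evolution of $z(0)$ and the waves generated by $\sigma$ on the intervals $I_j\cap[0,t_k]$, $j\le k$. Apply Lemma \ref{L:lin}(b) for $j\le k-2$, and \eqref{kato} to the other terms. With \eqref{control}, this gives
\begin{equation}\label{X0}
X^0\lesssim\Big(K+\sum_{j\le k}e^{-(k-j)/3}X_j^{1/2}\Big)^2\lesssim K^2+P_k .
\end{equation}

\textbf{Step 2. Use of the energy.} The function $z_1=z-z_0$ has the same source as $z$ and vanishes at $t_k$. Subtract the identities \eqref{linid} for $z$ and $z_1$. Every remaining term contains $g_0$, so
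\[
\big|[q(z)]-q(z_1(t_l))\big|+\big|[\|z\|_{H^1}^2]-\|z_1(t_l)\|_{H^1}^2\big|\lesssim X^0+(XX^0)^{1/2}.
\]
Fix an absolute constant $\Gamma\ge m$ such that $A|q(v)|\le\frac\Gamma2\|v\|_{H^1}^2$ for all $v$. Then \eqref{mono} gives, for some absolute $c>0$,
\[
cX\le\big[J(\psi)+\tfrac\Gamma2\|z\|_{H^1}^2\big]+CX^0 .
\]
Define the density
\[
\mathfrak e=\Gamma\Big(\frac{|\nabla\psi|^2}2+\frac{|\psi|^2}8+\Re(L\psi\,\bar z)-\frac{|\varphi|^{\alpha+2}}{\alpha+2}\Big)-\Re\Big(\Big(G(\psi)-\frac\alpha{\alpha+2}N(\psi)\Big)\overline{D\psi}\Big).
\]
Then $\int\mathfrak e=\Gamma E(u)-\frac\Gamma2\|z\|_{H^1}^2-J(\psi)$. Conservation of energy yields
\begin{equation}\label{Xe}
cX\le-\Big[\int\mathfrak e\Big]+CX^0 .
\end{equation}
Let $B$ be a large integer and $s_0=B-k$. Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $0$ for $s\le s_0$ and to $1$ for $s\ge s_0+1$. We estimate $\chi\mathfrak e$ and $(1-\chi)\mathfrak e$ separately.

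\textbf{Step 3. The exterior region.} Let $\tilde\chi=\chi(\cdot+1)$. We differentiate $\int\chi\mathfrak e$, which is justified by mollifying in time. Each term is the pairing of a time derivative, estimated by \eqref{control}, with a factor supported in $s\ge s_0$.

The terms containing $\partial_t\psi$ require $\tilde\chi\psi^\flat\in H^2$ or $\tilde\chi z^\flat\in H^1$. In $(\chi L\psi,\partial_tz)$ we use $L\psi=mz+N(\psi)$ and $\|e^s\partial_tz\|_{H^{-1}}\lesssim\dd^{1/2}$. In $(\chi N(\varphi),\partial_t\varphi)$ we use $\|\chi N(\varphi)^\flat\|_{H^{3/4}}\lesssim\|\tilde\chi\varphi^\flat\|_{H^1}$, which follows from Lemma \ref{L:mult}. Altogether,
\[
\Big|\frac d{dt}\int\chi\mathfrak e\Big|\lesssim\big(\|\tilde\chi\psi^\flat\|_{H^2}+\|\tilde\chi z^\flat\|_{H^1}\big)\dd^{1/2}.
\]
Lemma \ref{L:split}(b) with $w=\operatorname{sech}(s-s_0)$ gives $\|\tilde\chi\psi^\flat\|_{H^2}+\|\tilde\chi z^\flat\|\lesssim e^{-s_0}\mu(\varphi)$. Interpolating with the $H^{5/4}$ bound in \eqref{control}, we get, for any $\epsilon>0$,
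\[
\Big|\frac d{dt}\int\chi\mathfrak e\Big|\le\epsilon\,\dd+C_\epsilon e^{-2s_0}\mu(\varphi)^2 .
\]
Since $t_l-t_k\le e^{-2k}$, Lemma \ref{L:shell} implies
\begin{equation}\label{ext}
\Big|\Big[\int\chi\mathfrak e\Big]\Big|\le\frac c2X+Ce^{-2B}(K^2+X_*).
\end{equation}

\textbf{Step 4. The interior region at time $t_k$.} On $\{s\le s_0+2\}$, the $H^2$ norm of $\psi(t_k)$ and the $H^1$ norm of $z(t_k)$ are $O(K+e^BX_k^{1/2})$. For $k\ge0$ this follows from \eqref{control} and the choice of $t_k$. For $k=-1$ it follows from Lemma \ref{L:split}(b). Hence
\begin{equation}\label{int1}
\int(1-\chi)\mathfrak e(t_k)\lesssim K^2+e^{2B}P_k .
\end{equation}

\textbf{Step 5. The interior region at time $t_l$.} By Taylor's formula and \eqref{nearHardy},
\[
\frac{|\varphi|^{\alpha+2}}{\alpha+2}\le\Big(\frac18+\frac\delta2\Big)|\psi|^2+\Re(N(\psi)\bar z)+\Big(\frac12+V_\varphi\Big)|z|^2 .
\]
Since $L\psi=mz+N(\psi)$, the first bracket in $\mathfrak e$ is at least
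\[
\tfrac12|\nabla\psi|^2+(m-\tfrac12)|z|^2-\tfrac\delta2|\psi|^2-V_\varphi|z|^2 .
\]
The last term of $\mathfrak e$ is bounded in absolute value by $(m|z|+\alpha|\psi|)|\nabla\psi|$. As $\Gamma\ge m$, we obtain, for $\alpha^2\le\delta$,
\begin{equation}\label{lower}
\mathfrak e\ge-C\delta|\psi|^2-CV_\varphi|z|^2 .
\end{equation}
By Lemma \ref{L:mult} and \eqref{control}, at time $t_l$,
\[
\int(1-\chi)V_\varphi|z|^2\le o_\alpha(1)e^{2s_0}\dd(t_l)\le o_\alpha(1)e^{2(n+B)}X_* .
\]
By Lemma \ref{L:split}(b), $\int(1-\chi)|\psi|^2\lesssim\|w\varphi\|^2$ with $w=(1+e^{s-s_0})^{-1}$. We split this norm into three regions.
\begin{itemize}
\item The region $s\le-l$ contributes $O(K^2+X_l)$, by \eqref{control}.
\item The region $s\ge s_0$ contributes $O(\mu(\varphi)^2)=O(K^2+X_*)$.
\item The remaining region contributes at most $\sum_{j=k-B}^la_j(t_l)^2$. By Lemma \ref{L:shell} and Young's inequality, this is $O\big((n+B)K^2+\sum_{i=k-B-1}^lX_i\big)$.
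\end{itemize}
Consequently
\begin{equation}\label{int2}
-\int(1-\chi)\mathfrak e(t_l)\lesssim\delta\big((n+B)K^2+e^{B}P_k+X+X_*\big)+o_\alpha(1)e^{2(n+B)}X_* .
\end{equation}

Insert \eqref{X0}, \eqref{ext}, \eqref{int1} and \eqref{int2} into \eqref{Xe}. Choose $\delta$ small and $B$ large, both absolute. Then take $\alpha$ small depending on $n$. This gives \eqref{star}.
\end{proof}

\subsection{Proof of Proposition \ref{P:apriori}}
If $i\le n-2$, then \eqref{star} with $k=-1$ and $l=i+1$ gives $X_i\le C_*nK^2+\frac14X_*$.

Let $i\ge n-1$, $l=i+1$ and $k=l-n$. Since $P_k\lesssim X_*$, \eqref{star} gives
\[
\sum_{j=k}^{i-1}P_j\lesssim P_k+\sum_{k<j<l}X_j\lesssim X_*+nK^2 .
\]
So $P_j\lesssim X_*/n+K^2$ for some $j\in[k,i-1]$. Applying \eqref{star} to the pair $(j,l)$, we get
\[
X_i\le CnK^2+\Big(\frac Cn+\frac14\Big)X_* ,
\]
with $C$ independent of $n$. Fix $n\ge4C$. Then $X_*\le CnK^2+\frac12X_*$, so $X_*\lesssim K^2$. Lemma \ref{L:shell} completes the proof. \qed

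\section{Resolution and the classification result}\label{s6}
\subsection{Resolution under a bound on the local mass}
The next result involves no restriction on the energy.

\begin{proposition}\label{P:res}
Let $\alpha$ be small. Assume that $\mu(\varphi(t))\le3^{-1/\alpha}$ on $[0,T_+)$ and that $\liminf_{t\to T_+}\|\nabla u(t)\|_{L^2}<\infty$. Then one of (a), (b), (c) holds.
\end{proposition}
\begin{proof}
Write $T=T_+$. The functional $J+Aq$ is bounded along a sequence of times tending to $T$. By \eqref{mono},
\[
\omega(t):=\Big(\int_t^T\dd\Big)^{1/2}\to0\qquad\text{as }t\to T .
\]
By \eqref{control}, for $t<t'$,
\begin{equation}\label{persist}
\|e^s(\varphi(t')-\varphi(t))\|_{H^{-1}}\lesssim|t'-t|^{1/2}\omega(t).
\end{equation}

\textbf{Step 1. The radiation.} Let $Z$ be the function on $\R^3$ corresponding to $z$. By \eqref{kato} and \eqref{control},
\[
\|Z(t')-e^{i(t'-t)\Delta}Z(t)\|_{\dot H^1}\lesssim\omega(t).
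\]
If $T=\infty$, there is therefore $u_+$ with $Z(t)-e^{it\Delta}u_+\to0$ in $\dot H^1$. By density and dispersion, $\||x|^{-1}e^{it\Delta}u_+\|_{L^2}\to0$. Hence $G(\psi(t))=mz(t)\to0$ in $L^2$. In this case we put $\psi^*=0$.

If $T<\infty$, then $z(t)\to z^*$ in $H^1$. By \eqref{persist}, $\varphi(t)$ has a distributional limit $\varphi^*$. It belongs to $H^1$, and it is the weak limit along every sequence of times on which $\varphi$ is bounded. Put $\psi^*=\varphi^*-z^*$. Then $G(\psi^*)=mz^*$.

\textbf{Step 2. The number of bubbles is constant.} Let $r(t)=\psi(t)-\psi^*$. Suppose that $t_n\to T$ and that $r(t_n)$ is bounded in $H^1$. Then $G(r(t_n))\to0$ in $H^{-1}$, by Step 1 and \eqref{BL}, so Lemma \ref{L:PS} applies. If $T<\infty$, its centers tend to $\pm\infty$, since $r(t_n)\rightharpoonup0$.

In both cases each profile $U^j$ is a weak limit of translates of $\psi(t_n)$, and of the same translates of $\varphi(t_n)$. Thus $|U^j|^\alpha\le\frac12$, and $U^j\in\mathcal M$ by Lemma \ref{L:coer}. It follows that every finite limit point of $\|r(t)\|_{H^1}^2$ is an integer multiple of $\|\mathcal W\|_{H^1}^2$. This function of $t$ is continuous and has a finite limit point. Hence
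\[
\|r(t)\|_{H^1}^2\to\kappa\|\mathcal W\|_{H^1}^2
\]
for some integer $\kappa\ge0$. In particular $u$ is bounded, and every sequence $t_n\to T$ has a subsequence with exactly $\kappa$ bubbles.

\textbf{Step 3. The scales.} Let $s_n$ be the center of one of these bubbles, with profile $U$.

Suppose that $T<\infty$ and $T-t_n\lesssim e^{2s_n}$ along a subsequence. Then \eqref{persist} gives $(\varphi(t_n)-\varphi^*)(\cdot+s_n)\rightharpoonup0$. This is impossible, because $\varphi(t_n)-\varphi^*=r(t_n)+o(1)$. Hence $e^{2s_n}=o(T-t_n)$.

Suppose that $T=\infty$ and $t_n\lesssim e^{2s_n}$ along a subsequence. Compare $\varphi(t_n)$ with $\varphi(t)$ for fixed $t$. By \eqref{persist}, $\|e^sU\|_{H^{-1}}\lesssim\omega(t)$ for every $t$, which contradicts $U\ne0$. Hence $e^{2s_n}=o(t_n)$.

\textbf{Step 4. There is at most one bubble.} Assume $\kappa\ge2$. Take $t_n\to T$, and let $s_n$ be the largest center of $r(t_n)$. By Step 3, the interval $[t_n,t_n+e^{2s_n}]$ lies in $[0,T)$ for large $n$. Choose $t_n'$ in it at which \eqref{control} holds and $e^{2s_n}\dd(t_n')\le2\omega(t_n)^2$. For every $R$,
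\begin{equation}\label{onebubble}
\|\psi(t_n')-U(t_n')\|_{H^2(s\le s_n+R)}\lesssim e^R\omega(t_n)\to0 .
\end{equation}
Let $s_n^1<\dots<s_n^\kappa$ be the centers of $r(t_n')$, along a subsequence. If $s_n^\kappa-s_n\to\infty$ along a further subsequence, then \eqref{persist} shows that $\varphi(t_n)(\cdot+s_n^\kappa)$ has a nonzero weak limit. This contradicts the choice of $s_n$. So all the centers $s_n^j$ are at most $s_n+O(1)$.

By \eqref{onebubble}, the translates of the single element $U(t_n')\in\mathcal M$ by $s_n^1$ and by $s_n^\kappa$ both have nonzero weak limits. This is impossible, since $s_n^\kappa-s_n^1\to\infty$. Thus $\kappa\le1$.

\textbf{Step 5. Conclusion.} Recall that $\varphi=r+\psi^*+z$. If $\kappa=1$, the distance from $r(t)$ to $\mathcal M\setminus\{0\}$ tends to $0$. Steps 1 and 3 then give (b) or (c). If $\kappa=0$ and $T=\infty$, we have (a). If $\kappa=0$ and $T<\infty$, then $u(t)$ converges in $\dot H^1$. It could then be continued by Proposition \ref{P:lwp}, a contradiction.
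\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
Take $\delta_0=\delta$ from Proposition \ref{P:apriori}. Under the hypothesis of Theorem \ref{T2}, \eqref{Wfacts} shows that for every fixed $C$,
\[
(CK)^\alpha\le\tfrac14(1+\delta)^{1/2}+o_\alpha(1)<\tfrac14+\tfrac\delta4
\]
when $\alpha$ is small. Also $\mu(\varphi(0))\le2K$, and $\mu(\varphi(t))$ is continuous. Proposition \ref{P:apriori} and a continuity argument give, on all of $[0,T_+)$,
\[
\mu(\varphi(t))\lesssim K\qquad\text{and}\qquad\mu(\varphi(t))\le3^{-1/\alpha}.
\]
This proves \eqref{morrey}. If $\liminf_{t\to T_+}\|\nabla u(t)\|_{L^2}<\infty$, Proposition \ref{P:res} applies. Otherwise $T_+<\infty$ by Lemma \ref{L:virial}, and (d) holds. Theorem \ref{T2} is proved.

Under the hypothesis of Theorem \ref{T1}, Lemma \ref{L:virial} provides a time $t_0$ with $\|\nabla u(t_0)\|_{L^2}^2\le(1+\delta_0)^{1/\alpha}\|\nabla W\|_{L^2}^2$. Apply Theorem \ref{T2} from that time. \qed

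\appendix
\section{Proof of the local results}
We use the Lorentz embeddings $\dot H^1\subset L^{6,2}$ and $L^{6/5,2}\subset\dot H^{-1}$. We also use the endpoint Strichartz estimate of Keel and Tao \cite{KT}:
\[
\|w\|_{L_t^\infty L^2\cap L_t^2L^{6,2}}\lesssim\|w(\tau)\|_{L^2}+\|(i\partial_t+\Delta)w\|_{L_t^2L^{6/5,2}+L_t^1L^2}.
\]
H\"older's inequality gives $\||x|^{-b}|v|^\alpha\|_{L^{3/2,\infty}}\lesssim\|v\|_{L^6}^\alpha$. So every $u_0\in\dot H^1$ is the center of a closed ball $\mathfrak B\subset\dot H^1$ with the following property. For $v\in\mathfrak B$ we have $|x|^{-b}|v|^\alpha\le V_0+V_v$, where $V_0$ is a fixed bounded function of compact support and $\|V_v\|_{L^{3/2,\infty}}$ is as small as we wish.

This has two consequences. First, let $u,v$ be weakly continuous solutions with values in $\mathfrak B$ on a short interval $I$, and let $(u-v)(\tau)\in L^2$ for some $\tau\in I$. Then $u-v\in L^\infty_tH^1$, and the Strichartz estimate gives
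\begin{equation}\label{diff}
\|u-v\|_{L_t^\infty L^2\cap L^2_tL^{6,2}}\lesssim\|(u-v)(\tau)\|_{L^2}.
\end{equation}
Second, let $E_\epsilon$ be the energy with $|x|^{-b}$ replaced by $(|x|^2+\epsilon^2)^{-b/2}$. If $v$ and $v+w$ lie in $\mathfrak B$, then
\begin{equation}\label{convex}
E_\epsilon(v+w)\ge E_\epsilon(v)+\langle E_\epsilon'(v),w\rangle+\tfrac14\|\nabla w\|_{L^2}^2-C\int V_0|w|^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:lwp}]
We use the energy method. Let $u_{0,\epsilon}\in C_c^\infty$ tend to $u_0$ in $\dot H^1$. The regularized equation is mass-subcritical with a smooth bounded coefficient. It has a global $H^1$ solution $u_\epsilon$, which conserves $E_\epsilon$ and satisfies the virial identity \cite{Caz}.

Put $w=u_\epsilon(t)-u_{0,\epsilon}$. As long as $u_\epsilon$ stays in $\mathfrak B$, the equation gives $\|w\|_{\dot H^{-1}}\lesssim|t|$, and so $\|w\|_{L^2}^2\lesssim|t|$. Since $E_\epsilon'(u_{0,\epsilon})\to E'(u_0)$ in $\dot H^{-1}$, we also have $\langle E_\epsilon'(u_{0,\epsilon}),w\rangle\to0$ as $(\epsilon,t)\to0$. By \eqref{convex}, $\|\nabla w\|_{L^2}\to0$ as $(\epsilon,t)\to0$. Thus, for small $\epsilon$, $u_\epsilon$ stays in the ball of half the radius on a fixed time interval. A subsequence converges weakly at each time to a weakly continuous solution $u$, which is strongly continuous at $t=0$.

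Uniqueness follows from \eqref{diff}. Repeating the construction from any other time then shows that $u\in C_t\dot H^1$.

Apply \eqref{convex} with $v=u(t)$ and $w=u_\epsilon(t)-u(t)\rightharpoonup0$. We obtain
\[
E(u_0)\ge E(u(t))+\tfrac14\limsup_{\epsilon\to0}\|\nabla(u_\epsilon(t)-u(t))\|_{L^2}^2 .
\]
Starting from other times, we see that every time is a local maximum of the continuous function $E(u(t))$. So this function is constant, and $u_\epsilon(t)\to u(t)$ strongly. The integrated virial identity then passes to the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:time}]
It suffices to work on a short interval $I\ni t_0$. Let $\delta_hu=u(\cdot+h)-u$, which takes values in $\dot H^1\cap\dot H^{-1}\subset L^2$. Averaging \eqref{diff} over $\tau\in I$ gives
\[
\|\delta_hu\|_{L^2(I;L^{6,2})}\lesssim\|\delta_hu\|_{L^2(I;L^2)}.
\]
Locally in time, $u-u(t_0)$ belongs to $L^2_t\dot H^1\cap H^1_t\dot H^{-1}$. This space is contained in $H_t^{1/2}L^2$, by Plancherel and Cauchy--Schwarz. Hence $h^{-2}\|\delta_hu\|^2_{L^2(I;L^{6,2})}$ is integrable near $h=0$. Moreover
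\[
\|\delta_h\varphi\|+\|\delta_hN(\varphi)\|_{H^{-1}}\lesssim\|\delta_hu\|_{L^{6,2}}.
\]
So, for $\chi\in C_c^\infty(I)$, we have $\chi\varphi\in H^{1/2}(\R;L^2)$ and $\chi N(\varphi)\in H^{1/2}(\R;H^{-1})$. The first assertion follows by Plancherel and dominated convergence.

Let $v_1,v_2,v_3$ be the Fourier transforms in time of $\chi\varphi$, $\chi N(\varphi)$, $\chi'\varphi$ at frequency $\tau$. Then
\[
a(\tau):=\langle\tau\rangle^{1/2}\big(\|v_1\|+\|v_2\|_{H^{-1}}+\|v_3\|\big)\in L^2(\R).
\]
By \eqref{cyl}, the transform of $\chi G(\varphi)$ is
\[
\widehat G=Lv_1-v_2=-e^{2s}(\tau v_1+iv_3).
\]
Let $w=(e^{2s}+\langle\tau\rangle^{-1})^{-1/2}$, so that $w\le\min(e^{-s},\langle\tau\rangle^{1/2})$ and $|w'|\le w$. Pairing the last identity with $w^2v_1$ gives $\|wv_1\|_{H^1}\lesssim a(\tau)$. Therefore $\|w\widehat G\|_{H^{-1}}\lesssim a(\tau)$. Finally,
\[
e^{-s}\widehat G=(we^s)\Big(w\widehat G-\langle\tau\rangle^{-1}w(\tau v_1+iv_3)\Big),
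\]
and $we^s$ is bounded, together with its derivative, uniformly in $\tau$. Thus $\|e^{-s}\widehat G\|_{H^{-1}}\lesssim a(\tau)$, which proves the second assertion.
\end{proof}

\end{document}
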